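# Linnik's theorem for Frobenius angles, with an absolute exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take one or two non-CM newforms and a box of Frobenius angles of Sato–Tate measure $\mu$. We show that the least prime with angles in the box is at most $(Q/\mu)^{C/\mu}$, where $Q$ is the product of the weights and levels and $C$ is absolute. The prime may also be placed in a residue class and a short interval. We also improve the rate in the joint Sato–Tate law from $(\log x)^{-1/2+o(1)}$ to $(\log x)^{-1+o(1)}$. The tools are a zero-free region and a log-free zero density estimate that lose nothing as the degree grows.

## 1. Introduction

Let $r\in\{1,2\}$. Let $f_1,\dots,f_r$ be non-CM holomorphic newforms of even weights $k_i\ge2$, arbitrary levels $N_i$ and trivial nebentypus. If $r=2$, assume that $f_2$ is not a twist of $f_1$. Fix a reduced residue class $b \bmod q$ and put
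$$N=qN_1\cdots N_r,\qquad Q=Nk_1\cdots k_r .$$
For $p\nmid N$ write $a_{f_i}(p)=2p^{(k_i-1)/2}\cos\theta_{i,p}$ and $\theta_p=(\theta_{i,p})_i\in[0,\pi]^r$. These points are equidistributed for $d\mu_{ST}=\prod_i\frac2\pi\sin^2\theta_i\,d\theta_i$, by [BLGHT] for $r=1$ and by [Ha, Wo] for $r=2$.

Let $\mathbf I=I_1\times\dots\times I_r\subseteq[0,\pi]^r$ be a box of volume $|\mathbf I|$, and let $\mu=\mu_{ST}(\mathbf I)$. *Linnik's problem* asks for the least prime with $\theta_p\in\mathbf I$. Linnik's classical theorem bounds the least prime in a progression by an absolute power of the conductor needed to detect the progression. For angles, the known powers grow as $\mathbf I$ shrinks.

### Previous results

Lemke Oliver and Thorner [LT] studied this problem. For $r=q=1$ and squarefree level, their work combined with Newton–Thorne [NT] gives
$$p\ll (Q/\mu)^{C\mu^{-5}\log(3/\mu)}.$$
It also gives primes in $[x,x+x^{1-\delta}]$ with $\delta\asymp\mu^4/\log(3/\mu)$. They identified the dependence of the zero-free region on the degree as an obstacle to progress. Thorner [T1] lowered the exponent to $\mu^{-2}$, up to logarithmic factors.

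For pairs, the best known result is Thorner's [T2, Theorem 2.1]. When each form has squarefree level or comes from an elliptic curve, it states that
$$\#\{p\le x: p\nmid N,\ \theta_p\in\mathbf I\}=\pi(x)\Big(\mu+O\Big(\frac{\log(Q\log x)}{\sqrt{\log x}}\Big)\Big).$$
This gives $\log p\ll\mu^{-2}\log^2(Q/\mu)$ for the least prime. For general levels his error term is the square root of the one displayed.

### New results

For $\mu>0$ put
$$\kappa=\frac{\log(2|\mathbf I|/\mu)}{|\mathbf I|}.$$
Since $\mu\le\frac2\pi|\mathbf I|$, we have $1/|\mathbf I|\le\kappa\le1/\mu$.

**Theorem 1.** For each $\varepsilon\in(0,1)$ there is a constant $C(\varepsilon)$, depending only on $\varepsilon$, with the following property. If $0<h\le x$ and
$$\log x\ge C(\varepsilon)\,\kappa\log\frac{Qx}{\mu h},$$
then
$$\Bigg|\sum_{\substack{x<p\le x+h\\ p\equiv b\ (q),\ \theta_p\in\mathbf I}}\log p-\frac{\mu h}{\varphi(q)}\Bigg|\le\varepsilon\,\frac{\mu h}{\varphi(q)} .$$
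In particular, there is an absolute constant $C$ such that the least prime $p\nmid N$ with $p\equiv b\pmod q$ and $\theta_p\in\mathbf I$ satisfies
$$p\le (Q/\mu)^{C\kappa}\le(Q/\mu)^{C/\mu}.$$

For large $x$, the theorem permits $h=x^{1-\delta}$ with $\delta\gg_\varepsilon\mu$.

**Theorem 2.** Let $q=1$. For $x\ge16$, with an absolute implied constant,
$$\#\{p\le x: p\nmid N,\ \theta_p\in\mathbf I\}=\pi(x)\Big(\mu+O\Big(\frac{\log(Q\log x)\,(\log\log x)^{r-1}}{\log x}\Big)\Big).$$

This is new even for one form, where [T1, HIJT] have $\sqrt{\log x}$ in the denominator.

**Corollary 3.** For a single form $f$ of weight $k$, the number of extremal primes $p\le x$, meaning those with $|a_f(p)|\ge\lfloor2p^{(k-1)/2}\rfloor$, is
$$\ll_f x(\log\log x)^6/(\log x)^4.$$

For a general newform, the previous bound was $x(\log x)^{-2+o(1)}$ [GTW].

The exponent in Theorem 1 is the natural one. For $n\ge2$, the measure $\frac2n\sum_{0<j<n}\sin^2(j\pi/n)\,\delta_{j\pi/n}$ misses open intervals of length $\pi/n$. Yet it agrees with $\mu_{ST}$ on the character of $\mathrm{Sym}^m$ for every $m\le2n-3$. Detecting such an interval $I$ therefore requires $m\gg1/|I|$. For squarefree level, the analytic conductor of $\mathrm{Sym}^mf$ has logarithm $\asymp m\log(Qm)$.

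So for $r=q=1$ and $I$ bounded away from $0$ and $\pi$, Theorem 1 bounds the least prime by an absolute power of the conductor needed to detect $I$, as in Linnik's theorem. This is not a lower bound for the prime: GRH gives much smaller bounds in both settings.

### Method

We start from the idea used by Hoey, Iskander, Jin and Trejos Suárez [HIJT], following [HR, T1]. Since all symmetric powers are automorphic, auxiliary products with nonnegative coefficients give zero-free regions that are uniform in $m$ and have no exceptional zero. Their products have degree about $m^2$. We add two things.

1. We build a product with fractional exponents whose total degree is $O(m)$ (Section 3).
2. We prove a log-free density estimate for the whole family by induction on scales (Section 4). Equidistribution at a coarse scale supplies the large sieve inequality at a finer scale.

For $q\ge3$ we use the recent exclusion of Landau–Siegel zeros of Dirichlet $L$-functions, stated in (F4) below. The case $q=1$, including Theorem 2 and Corollary 3, does not use it.

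All constants are absolute unless indicated otherwise.

## 2. The $L$-functions

Let $G=SU(2)^r\times(\mathbb Z/q\mathbb Z)^\times$, with Haar probability measure and inner product $\langle\cdot,\cdot\rangle$. Put $U_a(\theta)=\sin a\theta/\sin\theta$, the character of $\mathrm{Sym}^{a-1}$. The irreducible characters of $G$ are
$$\chi=U_{\mathbf a}\psi,\qquad U_{\mathbf a}=\prod_iU_{a_i}(\theta_i),\qquad \psi \bmod q .$$
The degree of $\chi$ is $d=d_\chi=|\mathbf a|:=a_1\cdots a_r$. Set
$$\delta_\chi=\langle\chi,1\rangle,\qquad \ell_\chi(t)=d\log\big(Qd(|t|+2)\big).$$

For $p\nmid N$, let $g_p$ be the conjugacy class $(\theta_p,\ p\bmod q)$, and let $g_{p^j}=g_p^j$. Put $\Lambda^*(n)=\Lambda(n)1_{(n,N)=1}$. Define
$$L(s,\chi)=L\big(s,\mathrm{Sym}^{a_1-1}f_1\times(\mathrm{Sym}^{a_2-1}f_2\otimes\psi^*)\big),$$
where $\psi^*$ is the primitive character inducing $\psi$, and $f_2$ is omitted if $r=1$.

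By [NT], every $\mathrm{Sym}^mf_i$ is a cuspidal automorphic representation of $GL_{m+1}(\mathbb A_{\mathbb Q})$. Rankin–Selberg theory and temperedness give the following two facts (see [T2, §3]).

**(F1)** We have $-L'/L(s,\chi)=\sum\Lambda_\chi(n)n^{-s}$ with $|\Lambda_\chi(n)|\le d\Lambda(n)$. If $(n,N)=1$, then $\Lambda_\chi(n)=\Lambda(n)\chi(g_n)$.

**(F2)** The function $(s(s-1))^{\delta_\chi}q_\chi^{s/2}\prod_{j\le d}\Gamma_{\mathbb R}(s+m_j)L(s,\chi)$ is entire of order one and satisfies the usual functional equation. Here $m_j\in\frac12\mathbb Z$ and $0\le m_j\le dQ$. Its zeros $\rho=\beta+i\gamma$ satisfy $0<\beta<1$.

In (F2), a pole would force $a_1=a_2=a$ and $|U_a(\theta_{1,p})|=|U_a(\theta_{2,p})|$ for all $p\nmid N$. For $a\ge2$ this contradicts qualitative joint equidistribution. So only $\zeta(s)$ has a pole.

**(F3)** The conductor satisfies $q_\chi\le N^d$.

To see this, recall that a Weil–Deligne representation $W$ has conductor exponent equal to a tame term, at most $\dim W$, plus $\int_0^\infty\operatorname{codim}W^{I^t}dt$. Here $I^t$ denotes the upper ramification groups. If $I^t$ acts nontrivially, the exponent is at least $1+t$. Let $p^e\,\|\,N$ with $e\ge1$. For $t>e-1$, the group $I^t$ therefore acts trivially on the local parameters of the $f_i$ and $\psi^*$, and hence on that of $L(s,\chi)$. So the exponent of $p$ in $q_\chi$ is at most $d+d(e-1)$.

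**(F4)** Dirichlet $L$-functions modulo $q$ have no zeros in $\sigma\ge1-c/\log(q(|t|+2))$.

This is classical apart from a possible real zero of a real character of conductor $q'\ge3$. By [OAI], such a zero satisfies $(1-\beta)\log q'\ge c$. See [Ke, Gu] for further proofs.

From (F1)–(F3) and the Hadamard factorization [IK, §5.3], for $s=\sigma+it$ with $1<\sigma\le2$,
$$\Re\sum_n\frac{\Lambda^*(n)\chi(g_n)}{n^s}=\delta_\chi\Re\frac1{s-1}-\sum_\rho\Re\frac1{s-\rho}+O(\ell_\chi(t)).\tag{1}$$
The primes dividing $N$ contribute $O(d\log N)$ to the error.

Call a class function *positive* if it is a finite combination of irreducible characters with nonnegative coefficients. Products of positive functions are positive.

Suppose $F$ is positive, its value at the identity is $O(d_\chi)$, and its constituents have degree $O(d_\chi)$. Sum (1) over the constituents and discard zeros. For any zero $\rho$ of $L(s,\chi)$ this gives
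$$\Re\sum_n\frac{\Lambda^*(n)F(g_n)}{n^s}\le\langle F,1\rangle\Re\frac1{s-1}-\langle F,\chi\rangle\Re\frac1{s-\rho}+O(\ell_\chi(t)).\tag{2}$$
The term containing $\rho$ may also be dropped.

## 3. A zero-free region with no loss in the degree

**Lemma 4.** The positive function $P_a=5\sum_{j\le a}j^{-2}U_j^2$ satisfies
$$|U_a|\le P_a,\qquad P_a(0)=5a,\qquad\langle P_a,1\rangle<9,\qquad\langle U_R^2P_a,1\rangle\le5(2+\log R).$$

*Proof.* The last three statements follow from $U_j(0)=j$ and the Clebsch–Gordan identity $\langle U_R^2U_j^2,1\rangle=\min(R,j)$.

For the first, by symmetry we may take $0<\theta\le\pi/2$. Put $J=\lfloor\pi/(2\theta)\rfloor\ge1$. For $j\le J$ we have $U_j(\theta)\ge2j/\pi$, so $P_a(\theta)\ge(20/\pi^2)\min(a,J)$. On the other hand,
$$|U_a(\theta)|\le\min\big(a,\pi/(2\theta)\big)\le2\min(a,J).\qquad∎$$

Put $P_\chi=\prod_iP_{a_i}(\theta_i)$, so that $|\chi|\le P_\chi$. Applying (2) to $P_\chi$ gives, for $0<\eta\le1$,
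$$\sum_n\frac{|\Lambda_\chi(n)|}{n^{1+\eta}}\ll\frac1\eta+\ell_\chi(0).\tag{3}$$
Insert this in (1) at $s=1+\eta+it$, and use $\Re\frac1{s-\rho}\ge\eta|s-\rho|^{-2}$. We obtain
$$\sum_\rho\Big|\frac{\eta}{1+\eta+it-\rho}\Big|^2\ll1+\eta\,\ell_\chi(t).\tag{4}$$
In particular, there are $O(\ell_\chi(t))$ zeros with $|\gamma-t|\le1$.

**Theorem 5.** Every zero $\rho=\beta+i\gamma$ of $L(s,\chi)$ satisfies $1-\beta\gg1/\ell_\chi(\gamma)$.

For $\mathrm{Sym}^mf$, this replaces the factor $m^2$ of [T1, HIJT] by $m$.

*Proof.* The case $d=1$ is (F4). Let $d\ge2$ and $\eta=1-\beta$. We may assume $\eta\le1/4$. Put $R=1000$.

*Case 1: some $a_i\ge R$, say $a_1$.* The functions $F_0=U_R(\theta_1)^2P_\chi$ and $F_1=U_R(\theta_1)^2\chi$ are positive, and $|F_1|\le F_0$. Lemma 4 and Clebsch–Gordan give
$$\langle F_0,1\rangle\le45(2+\log R)<401,\qquad\langle F_1,1\rangle\le1,\qquad\langle F_1,\chi\rangle=R.$$
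Apply (2) to $F_0$ at $1+\eta$ and to $F_1$ at $1+\eta+i\gamma$, and add. The left side is nonnegative, so
$$0\le\frac{402}\eta-\frac{1000}{2\eta}+O(\ell_\chi(\gamma)).$$
Hence $\eta\gg1/\ell_\chi(\gamma)$.

*Case 2: all $a_i<R$.* Let $V$ be $(d+U_{\mathbf a})^j$, normalized to have integral $1$. It is positive and pointwise nonnegative. As $j\to\infty$ it concentrates where $U_{\mathbf a}=d$. So we may fix $j$ with $\langle V,U_{\mathbf a}\rangle\ge3/2$. Only finitely many $\mathbf a$ occur, so all constants remain absolute.

Apply (2) to $V$ at $1+4\eta$ and to $V\psi$ at $1+4\eta+i\gamma$, and add. The left side is again nonnegative. If $\psi\ne1$, we get
$$0\le\frac1{4\eta}-\frac32\cdot\frac1{5\eta}+O(\ell_\chi(\gamma)).$$
If $\psi=1$, the right side has the additional terms
$$\frac{4\eta}{16\eta^2+\gamma^2}-\frac32\cdot\frac{5\eta}{25\eta^2+\gamma^2}\le0 .$$
In both cases $1/(20\eta)\ll\ell_\chi(\gamma)$. ∎

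## 4. Zero density by induction on scales

For $\mathbf A\in\mathbb Z_{\ge1}^r$, let $\mathcal F(\mathbf A)$ be the set of all $U_{\mathbf a}\psi$ with $\mathbf a\le\mathbf A$ coordinatewise. For $T\ge2$ put
$$\mathcal L=\mathcal L(\mathbf A,T)=|\mathbf A|\log(Q|\mathbf A|T).$$
Let $\mathcal N_{\mathbf A}(\eta,T)$ count, with multiplicity, the nontrivial zeros of $\prod_{\chi\in\mathcal F(\mathbf A)}L(s,\chi)$ with $\beta\ge1-\eta$ and $|\gamma|\le T$.

**Theorem 6.** There are absolute constants $K,c_1$ such that, for every $\mathbf A$,
$$\mathcal N_{\mathbf A}(\eta,T)\le Ke^{c_1\eta\mathcal L(\mathbf A,T)}\qquad(\eta>0,\ T\ge2).\tag{5}$$

Let $[g]$ denote the invariant probability measure on the conjugacy class of $g$. Define
$$\nu_{u,T}=T\sum_{u<\log n\le u+1/T}\frac{\Lambda^*(n)}n\,[g_n],\qquad\|\nu\|_{\mathbf A}^2=\sum_{\chi\in\mathcal F(\mathbf A)}|\nu(\chi)|^2,$$
where $\nu(\chi)=\int\chi\,d\nu$. For every reduced class $b'$, the Brun–Titchmarsh inequality gives
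$$T\sum_{\substack{u<\log n\le u+1/T\\ n\equiv b'\ (q)}}\frac{\Lambda(n)}n\ll\frac1{\varphi(q)}\qquad\big(u\ge4\log(qT)\big).\tag{6}$$
Proper prime powers contribute only $O(Te^{-u/2})$ here. By orthogonality, $\|\nu_{u,T}\|_{\mathbf 1}\ll1$ in the same range, where $\mathbf 1=(1,\dots,1)$.

### 4.1 Changing scale costs only a power

**Lemma 7.** Let $0\le\nu'\le\nu$ be finite conjugation-invariant measures on $G$, and let $\mathbf B\le\mathbf A$. Then
$$\|\nu'\|_{\mathbf A}\ll(|\mathbf A|/|\mathbf B|)^3\,\|\nu\|_{\mathbf B}.$$

*Proof.* On $SU(2)$, let $E_A$ be the indicator of $\{\theta\le1/A\}$, normalized to have integral $1$. Then $E_A\ll A^3$. For $a\le A$ we have $U_a\ge a\cos1$ on its support, so $\langle E_A,U_a\rangle\ge a/2$.

With $J=\lceil B/2\rceil$, let
$$F_B=\Big(\sum_{j\le J}jU_j\Big)^2\Big/\sum_{j\le J}j^2 .$$
This function is nonnegative with integral $1$, so $|\langle F_B,U_a\rangle|\le a$. The coefficient vanishes for $a>B$. Also $F_B\gg B^3$ for $\theta\le1/B$. Hence $E_A\ll(A/B)^3F_B$ pointwise when $B\le A$.

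On $G$, let $E$ and $F$ be $\prod E_{A_i}$ and $\prod F_{B_i}$, each multiplied by $\varphi(q)$ times the indicator of $1\bmod q$. Then
$$0\le\nu'*E\ll(|\mathbf A|/|\mathbf B|)^3\,\nu*F.$$
For a bounded class function $\Phi$, Plancherel's formula reads
$$\|\nu*\Phi\|_2^2=\sum_\chi|\nu(\bar\chi)|^2\,|\langle\Phi,\chi\rangle|^2/d_\chi^2 .$$
It gives $\|\nu'\|_{\mathbf A}\ll\|\nu'*E\|_2$ and $\|\nu*F\|_2\le\|\nu\|_{\mathbf B}$. ∎

### 4.2 From primes to zeros

The zero detection below follows Turán, Fogels and Gallagher [Ga], as in [LT, ST]. We use two classical results.

* **Sós–Turán** (see [ST, Lemma 4.1]). If $z_1,\dots,z_n\in\mathbb C$ and $m\ge n$, then some integer $j\in[m,2m]$ satisfies $|\sum_iz_i^j|\ge(\max_i|z_i|/50)^j$.
* **Gallagher** [Ga, Theorem 1]. If $\sum|c_n|<\infty$, then
$$\int_{-2T}^{2T}\Big|\sum_nc_nn^{-i\tau}\Big|^2d\tau\ll\int_{\mathbb R}\Big|T\sum_{u<\log n\le u+1/T}c_n\Big|^2du .$$

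**Proposition 8.** There are absolute constants $C_1$ and $c_1\ge800$ with the following property. Let $\mathbf B\le\mathbf A$, let $\mathcal L=\mathcal L(\mathbf A,T)$, and put $M=1+\sup_{u\ge4\mathcal L}\|\nu_{u,T}\|_{\mathbf B}$. Then for all $\eta>0$,
$$\mathcal N_{\mathbf A}(\eta,T)\le C_1(|\mathbf A|/|\mathbf B|)^6M^2e^{c_1\eta\mathcal L}.$$

*Proof.* The total number of zeros up to height $T$ is $\ll q|\mathbf A|T\mathcal L\le e^{2\mathcal L}$. This settles $\eta\ge1/400$. The case $\eta<1/\mathcal L$ follows from the case $\eta=1/\mathcal L$ by monotonicity. So assume $1/\mathcal L\le\eta\le1/400$. Put $\lambda=\eta\mathcal L\ge1$ and $m=\lceil C_0\lambda\rceil$, where $C_0$ is a large constant.

Fix $\chi\in\mathcal F(\mathbf A)$ and $|\tau|\le2T$. Let $n_\chi(\tau)$ count the zeros with $\beta\ge1-\eta$ and $|\gamma-\tau|\le\eta$, and suppose $n_\chi(\tau)>0$. Put $s=1+\eta+i\tau$ and $z_\rho=\eta/(s-\rho)$. By (4), $\sum|z_\rho|^2\ll\lambda$. Each zero counted by $n_\chi(\tau)$ has $|z_\rho|\ge1/\sqrt5$, so $n_\chi(\tau)\ll\lambda$.

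There are $O(\lambda)$ zeros with $|z_\rho|\ge1/200$. The others contribute $O(\lambda200^{-j})$ to $\sum z_\rho^j$ for any $j\ge2$. Since $50\sqrt5<112$, the Sós–Turán theorem gives some $j\in[m,2m]$ with
$$\Big|\sum_\rho z_\rho^j\Big|\ge112^{-j}-O(\lambda200^{-j}).$$

Put $w_j(y)=e^{-y}y^{j-1}/(j-1)!$. Differentiating the partial fraction expansion of $L'/L$ a total of $j-1$ times gives
$$\sum_\rho z_\rho^j=-\eta\sum_n\frac{\Lambda_\chi(n)}{n^{1+i\tau}}\,w_j(\eta\log n)+O(d\eta^j).$$
The error accounts for the trivial zeros and, when $\chi=1$, for the pole. In that case $|\tau|>13$, because $n_\chi(\tau)>0$. The error is $O(\lambda200^{-j})$. So are the contributions of the following two sets of terms.

* By (3), the terms with $\log n\le5\mathcal L$ contribute $\ll\lambda(5\lambda)^{j-1}/(j-1)!$. This is $\ll\lambda200^{-j}$ if $C_0\ge3000$.
* Since $(\log n)^{j-1}/(j-1)!\le2^{j-1}\sqrt n$, the terms with $(n,N)>1$ contribute $\ll\eta d(\log Q)(2\eta)^{j-1}\ll\lambda200^{-j}$.

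Define
$$S_{\chi,j}(\tau)=\sum_{\log n>5\mathcal L}\frac{\Lambda^*(n)\chi(g_n)}{n^{1+i\tau}}\,w_j(\eta\log n).$$
For $C_0$ large we conclude that $\eta|S_{\chi,j}(\tau)|\ge\frac12112^{-2m}$. Thus, for every $|\tau|\le2T$,
$$n_\chi(\tau)\le e^{O(\lambda)}\eta^2\sum_{j=m}^{2m}|S_{\chi,j}(\tau)|^2 .$$
Integrate over $\tau$ and sum over $\chi$. Each zero counted by $\mathcal N_{\mathbf A}(\eta,T)$ contributes $2\eta$, so
$$\mathcal N_{\mathbf A}(\eta,T)\le e^{O(\lambda)}\,\eta\max_{m\le j\le2m}\sum_{\chi\in\mathcal F(\mathbf A)}\int_{-2T}^{2T}|S_{\chi,j}(\tau)|^2d\tau .\tag{7}$$

By Gallagher's lemma, the sum in (7) is $\ll\int\|\nu_u'\|_{\mathbf A}^2\,du$. Here $\nu'_u$ is $\nu_{u,T}$ with its $n$th term multiplied by $w_j(\eta\log n)1_{\log n>5\mathcal L}$. This measure vanishes for $u<4\mathcal L$, and otherwise
$$0\le\nu_u'\le e\,w_j(\eta(u+1))\,\nu_{u,T}.$$
On $[0,\infty)$ we have $0\le w_j\le1$ and $\int w_j=1$. Lemma 7 therefore bounds the sum in (7) by $O\big((|\mathbf A|/|\mathbf B|)^6M^2/\eta\big)$. ∎

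### 4.3 From zeros to primes

Fix $c_1$ as in Proposition 8 and put $c_2=16c_1$.

**Proposition 9.** Suppose (5) holds for a given $\mathbf A$ with some constant $K$. Then for $T\ge2$ and $u\ge c_2\mathcal L$,
$$\sum_{\chi\in\mathcal F(\mathbf A)}|\nu_{u,T}(\chi)-\delta_\chi|\ll Ke^{-c_3u/\mathcal L}+\frac1T .$$
The constant $c_3>0$ and the implied constant are absolute and independent of $K$.

*Proof.* Put $Z=Q|\mathbf A|T$ and $\Delta=Z^{-3}$. Note that $|\mathcal F(\mathbf A)|T\le Z$, $\mathcal L\le Z^2$ and $u\ge12\log Z$.

Let $H$ be the convolution of $T1_{(u,u+1/T]}$ with $\Delta^{-1}1_{[0,\Delta]}$. Its transform $\widetilde H(z)=\int H(y)e^{zy}dy$ satisfies $\widetilde H(0)=1$ and
$$|\widetilde H(z)|\le e^{u\Re z}\min\Big(1,\frac{4T}{\Delta|z|^2}\Big)\qquad(\Re z\le0).$$
The function $H$ differs from $T1_{(u,u+1/T]}$ only on two intervals of length $\Delta$. By (F1), and by (6) with modulus $1$ and $1/\Delta$ in place of $T$,
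$$\nu_{u,T}(\chi)=\sum_n\frac{\Lambda_\chi(n)}nH(\log n)+O(dT\Delta+T\mathcal Le^{-u}).$$

The sum equals $\frac1{2\pi i}\int_{(2)}-\frac{L'}L(s,\chi)\widetilde H(s-1)\,ds$. Move the contour to $\Re s=-1/4$, where $L'/L\ll\ell_\chi(t)$ by the functional equation. We may cross a trivial zero at $0$, of order at most $d$. The sum therefore equals
$$\delta_\chi-\sum_\rho\widetilde H(\rho-1)+O(e^{-u}T\mathcal L/\Delta).$$
Summed over $\chi$, all the errors so far are $O(1/Z)$. The zeros with $|\gamma|>Z^7$ contribute in total $\ll|\mathcal F(\mathbf A)|T\mathcal L/(\Delta Z^7)\le1/Z$.

By Theorem 5, the remaining zeros satisfy $1-\beta\ge\eta_0:=2c_3/\mathcal L$ for an absolute $c_3>0$. Also $\mathcal L(\mathbf A,Z^7)\le8\mathcal L$ and $8c_1\mathcal L\le u/2$. So these zeros contribute at most
$$\sum e^{-u(1-\beta)}=u\int_{\eta_0}^\infty\mathcal N_{\mathbf A}(\eta,Z^7)e^{-u\eta}d\eta\le Ku\int_{\eta_0}^\infty e^{-u\eta/2}d\eta=2Ke^{-c_3u/\mathcal L}.\qquad∎$$

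### 4.4 Proof of Theorem 6

Changing scale by a factor $R$ costs a power of $R$ in Proposition 8, but gains exponentially in $R$ in Proposition 9. This closes an induction.

Let $R\ge c_2$ and $K$ be constants, fixed below. We prove (5) by induction on $|\mathbf A|$, choosing $\mathbf B$ in Proposition 8 as follows.

If every $A_i<R$, take $\mathbf B=\mathbf 1$. Then $|\mathbf A|/|\mathbf B|\le R^2$, and $M\ll1$ by (6).

Otherwise, obtain $\mathbf B$ from $\mathbf A$ by replacing one coordinate $A_i\ge R$ by $\lfloor A_i/R\rfloor$. Then
$$R\le|\mathbf A|/|\mathbf B|\le2R\le R^2,\qquad\mathcal L(\mathbf A,T)\ge R\,\mathcal L(\mathbf B,T).$$
By induction, (5) holds for $\mathbf B$. Proposition 9 for $\mathbf B$ applies to every $u\ge4\mathcal L(\mathbf A,T)$. Bounding the $\ell^2$ norm by the $\ell^1$ norm, we get $M\ll1+Ke^{-4c_3R}$.

In both cases $M\le C_2(1+Ke^{-4c_3R})$, where $C_2$ is independent of $R$ and $K$. Proposition 8 gives
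$$\mathcal N_{\mathbf A}(\eta,T)\le C_1C_2^2R^{12}(1+Ke^{-4c_3R})^2\,e^{c_1\eta\mathcal L(\mathbf A,T)} .$$
Set $K=4C_1C_2^2R^{12}$, and fix $R$ so large that $Ke^{-4c_3R}\le1$. These choices are absolute, and (5) follows for $\mathbf A$. ∎

## 5. Proofs of the main results

Define a measure on $[0,\pi]^r$ by
$$\omega=\omega_{u,T}=\varphi(q)\,T\sum_{\substack{u<\log p\le u+1/T\\ p\equiv b\ (q)}}\frac{\log p}p\,\delta_{\theta_p}.$$
Theorem 6, Proposition 9 and orthogonality of the characters $\psi$ give
$$\sum_{\mathbf a\le\mathbf A}|\omega(U_{\mathbf a})-\mu_{ST}(U_{\mathbf a})|\ll e^{-c_3u/\mathcal L(\mathbf A,T)}+\frac1T\qquad\big(u\ge c_2\mathcal L(\mathbf A,T)\big).\tag{8}$$
In this range all the primes exceed $N$. Removing proper prime powers costs $O(q|\mathbf A|^2Te^{-u/2})=O(1/T)$.

We need majorants and minorants that remain efficient near $0$ and $\pi$. The construction is in the spirit of [CGT].

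**Lemma 10.** Let $I\subseteq[0,\pi]$ be an interval, let $s_I=\sup_I\sin\theta$, and let $A\ge1$ be an integer. There are $S^\pm$ in the span of $U_1,\dots,U_A$ with $S^-\le1_I\le S^+$ and
$$|\langle S^\pm,U_a\rangle|\ll\min\Big(\frac1a,\ |I|+\frac1A\Big),\qquad\mu_{ST}(S^+-S^-)\ll\frac{s_I^2+A^{-2}}A .$$

*Proof.* Work on $\mathbb R/2\pi\mathbb Z$, with $|t|$ the distance to $0$. Let $n=\lceil A/3\rceil$, and let $J(t)$ be $(\sin(nt/2)/\sin(t/2))^6$, normalized to have integral $1$. This is an even trigonometric polynomial of degree less than $A$. Since $J(t)\ll A(1+A|t|)^{-6}$, we have $\int J(t)(1+A|t|)^4dt\ll1$.

Let $\iota$ be the indicator of $I\cup(-I)$. Let $\partial(\theta)$ be the distance from $\theta$ to the endpoints of $\pm I$, and put $w=(1+A\partial)^{-4}$. The ratio $w(\theta-t)/w(\theta)$ lies between $(1+A|t|)^{-4}$ and $(1+A|t|)^4$. Hence $w*J\asymp w$. Also
$$|\iota*J(\theta)-\iota(\theta)|\le\int_{|t|\ge\partial(\theta)}J(t)\,dt\ll w(\theta).$$
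So for a large constant $C'$, the even polynomials $S^\pm=(\iota\pm C'w)*J$ majorize and minorize $\iota$.

The functions $\iota\pm C'w$ have total variation $O(1)$ and $L^1$ norm $O(|I|+1/A)$. The coefficient bound now follows from $\langle S,U_a\rangle=\widehat S(a-1)-\widehat S(a+1)$. The last bound follows from $S^+-S^-\ll w$ and $|\sin\theta|\le s_I+\partial(\theta)$. ∎

### Proof of Theorem 1

It suffices to obtain relative error $O(\varepsilon)$. Concavity of the sine gives $\mu_{ST}(I)\asymp|I|s_I^2$ and $|I|\ll s_I$. Apply Lemma 10 to $I_i$ with $A_i=\lceil1/(\varepsilon|I_i|)\rceil$. Then
$$\mu_{ST}(S_i^\pm)=(1+O(\varepsilon))\mu_{ST}(I_i),$$
and all coefficients of $S_i^\pm$ are $O(|I_i|)$.

Divide $(\log x,\log(x+h)]$ into $\lceil|\mathbf I|/(\varepsilon\mu)\rceil$ equal blocks $(u,u+1/T]$. Then $T\ge2$ and
$$\frac{|\mathbf I|}{\varepsilon\mu}\le T\ll\frac x{\varepsilon\mu h},\qquad\mathcal L(\mathbf A,T)\ll_\varepsilon\frac1{|\mathbf I|}\log\frac{Qx}{\mu h}.$$
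The hypothesis of the theorem gives $u/\mathcal L\gg_\varepsilon C(\varepsilon)\log(2|\mathbf I|/\mu)$. So for $C(\varepsilon)$ large, (8) applies and its right side is $O(\varepsilon\mu/|\mathbf I|)$. For every choice of signs, it follows that
$$\omega\Big(\prod_iS_i^\pm\Big)=(1+O(\varepsilon))\mu .$$
For $r=1$ use $S_1^-\le1_{\mathbf I}\le S_1^+$. For $r=2$ use
$$S_1^-S_2^++S_1^+S_2^--S_1^+S_2^+\le1_{\mathbf I}\le S_1^+S_2^+ .$$
In both cases $\omega(\mathbf I)=(1+O(\varepsilon))\mu$.

On each block $p=(1+O(\varepsilon))e^u$ and $e^u/T=(1+O(\varepsilon))(e^{u+1/T}-e^u)$. Summing over the blocks proves the estimate. For the least prime, take $\varepsilon=1/2$ and $h=x$. ∎

### Proof of Theorem 2

Put $y=\log x$. We may assume $y\ge4c_2\log(Qy)$, since otherwise the claim is trivial. Let $X=2^m$ be the largest power of $2$ not exceeding $y/(4c_2\log(Qy))$. Choose $T\in[y,2y]$ with $Ty/2\in\mathbb Z$, and let $u\ge y/2$. For $|\mathbf B|\le X$ we have $\mathcal L(\mathbf B,T)\le2|\mathbf B|\log(Qy)$, and hence
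$$u/\mathcal L(\mathbf B,T)\ge c_2X/|\mathbf B|.$$

Call a vector *dyadic* if its coordinates are powers of $2$. Let $\mathbf A$ be dyadic with $|\mathbf A|=X$. At most $i+1$ dyadic vectors $\mathbf B\le\mathbf A$ have $|\mathbf B|=X/2^i$. Group the $\mathbf a\le\mathbf A$ by the least dyadic $\mathbf B\ge\mathbf a$, and apply (8) to each $\mathbf B$. This gives
$$\sum_{\mathbf a\le\mathbf A}\frac{|\omega(U_{\mathbf a})-\mu_{ST}(U_{\mathbf a})|}{|\mathbf a|}\ll\frac1X\sum_{i\ge0}(i+1)2^ie^{-c_2c_32^i}+\frac1T\ll\frac1X .\tag{9}$$
For $r=1$, Lemma 10 with $A=X$ now gives $\omega(\mathbf I)=\mu+O(1/X)$.

For $r=2$ we use Smolyak's hyperbolic cross construction [Sm]. For $j\ge0$, let $S_j=S^+$ and $W_j=S^+-S^-$ come from Lemma 10 for $I_1$ with $A=2^j$. Set $S_{-1}=0$ and $W_{-1}=1$. Define $S_j',W_j'$ in the same way for $I_2$. Then $|1_{I_1}-S_j|\le W_j$ and $\mu_{ST}(W_j)\ll2^{-j}$, and likewise for $I_2$. Put
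$$\Phi=\sum_{j=0}^m(S_j-S_{j-1})\otimes S'_{m-j},\qquad\Psi=W_m\otimes1+\sum_{j=0}^m(W_j+W_{j-1})\otimes W'_{m-j}.$$
The identity
$$1_{\mathbf I}-\Phi=(1_{I_1}-S_m)\otimes1_{I_2}+\sum_{j=0}^m(S_j-S_{j-1})\otimes(1_{I_2}-S'_{m-j})$$
shows that $|1_{\mathbf I}-\Phi|\le\Psi$. Also $\mu_{ST}(\Psi)\ll(m+1)/X$.

Each summand of $\Phi$ and $\Psi$ has coefficients $O(1/|\mathbf a|)$, supported on $\mathbf a\le(2^j,2^{m-j})$ for some $j$. By (9), its integrals against $\omega$ and $\mu_{ST}$ differ by $O(1/X)$. Therefore
$$|\omega(\mathbf I)-\mu|\le|\omega(\Phi)-\mu_{ST}(\Phi)|+\omega(\Psi)+\mu_{ST}(\Psi)\ll\frac{m+1}X .$$

In both cases $\omega(\mathbf I)=\mu+O(\mathcal E)$, where $\mathcal E=\log(Qy)(\log y)^{r-1}/y$. Since $1/T\le\mathcal E$, the number of primes with $u<\log p\le u+1/T$ and $\theta_p\in\mathbf I$ is
$$\frac{e^u}{uT}\big(\mu+O(\mathcal E)\big).$$
Subtract $\mu$ times the same formula for the full box $[0,\pi]^r$, and sum over the blocks partitioning $(y/2,y]$. The total error is $O(\mathcal Ex/\log x)$. This also absorbs the primes up to $\sqrt x$. ∎

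### Proof of Corollary 3

An unramified extremal prime has $\theta_p$ within $O(p^{-1/4})$ of $0$ or $\pi$. For large $x$, the extremal primes in $(x,2x]$ therefore have angles in $[0,\delta]$ or $[\pi-\delta,\pi]$, where $\delta=C_f(\log\log x)^2/\log x$.

For these intervals $\mu\asymp\delta^3$ and $\kappa\log(Q/\mu)\ll_f\delta^{-1}\log^2(1/\delta)$. If $C_f$ is large, Theorem 1 applies with $q=1$, $h=x$ and $\varepsilon=1/2$. It bounds the number of such primes by $O(\delta^3x/\log x)$. Summing over dyadic intervals completes the proof. ∎
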